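# Isospectral hyperbolic surfaces of genus three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct two closed orientable hyperbolic surfaces of genus 3 that have the same Laplace spectrum but are not isometric. Such pairs were previously known only in genus at least 4. Each surface is glued from sixteen regular right-angled pentagons along a Schreier graph. Following an idea of de Smit, Gornet and Sutton, we tell the surfaces apart by their covering spectra. As algebraic curves they are Galois conjugate plane quartics, and we give their equations. All computations can be checked by hand.

## 1. Introduction

A *hyperbolic surface* here is a closed, connected, orientable surface of curvature −1. Two such surfaces are *isospectral* if their Laplacians have the same eigenvalues with the same multiplicities. By Huber's theorem, this is equivalent to having the same length spectrum [Bu2]. Isospectral surfaces have the same genus, and a classical problem asks in which genera there are isospectral surfaces that are not isometric.

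### Previous results

- Vignéras [Vi] found the first examples in 1980. Their genus is very large.
- Using Sunada's method [Su], Buser [Bu1] found examples in genus 5 and in every genus $g\ge7$. Brooks and Tse [BT] added genera 4 and 6 in 1987. See also [Bu2, Chapter 12].
- For metrics of *variable* curvature there are examples in genus 3 (Brooks and Tse [BT]) and genus 2 (Kang [Ka], Barden and Kang [BK]). These pairs become isometric when the metric has constant curvature, because the base orbifold then has a reflection; see [Ka, §3].

The hyperbolic problem has remained open in genera 2 and 3. The survey of Lauret and Linowitz [LL] states: "There are no known examples of non-isometric isospectral hyperbolic surfaces with genus 2 or 3, and it is suspected that in genus 2 such surfaces cannot exist."

### New result

We settle genus 3. Let $\ell$ be the side length of the regular right-angled hyperbolic pentagon, and let $\varphi=(1+\sqrt5)/2$.

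**Theorem.** *The hyperbolic surfaces $X_1,X_2$ of genus 3 defined in Section 2 have the following properties.*

1. *They are isospectral.*
2. *The number $2\ell$ lies in the covering spectrum of $X_1$ but not in that of $X_2$. In particular, there is no isometry $X_1\to X_2$, whether orientation-preserving or not.*
3. *As Riemann surfaces, $X_1$ and $X_2$ are the smooth plane quartics*
$$(1+t^2)^2(x^2-y^2)^2+4(1-t)(1+4t+t^2)(x^2-y^2)z^2+8(1+t^2)z^4=(1-4t+t^2)^2(x^2+y^2)^2$$
*with $t=\sqrt\varphi$ and $t=-\sqrt\varphi$, respectively.*

Together with [Bu1, BT], this gives the following.

**Corollary.** *Isospectral non-isometric hyperbolic surfaces exist in every genus $g\ge3$.*

We do not settle genus 2.

### Method and credit

De Smit, Gornet and Sutton [DGS] compare two Sunada-equivalent Schreier graphs. They find a length at which one graph acquires a new normal generator of its fundamental group, while in the other graph every loop of that length is a product of shorter loops. We use the same mechanism, at length $4\ell$, to prove non-isometry.

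They pass from graphs to surfaces by collapsing the metric. Our metric cannot be varied, so we replace the collapse by a sharp length estimate in the pentagon tiling (Lemma 3). As a by-product, part 2 shows that the covering spectrum is not a spectral invariant even in constant curvature, which [DGS] left open.

We build the surfaces by colouring the sides of a right-angled polygon, a standard construction (see [DJ]). The proof of isospectrality uses the fact that the two-dimensional irreducible representation of the dihedral group of order 8 is unchanged when its two generating reflections are exchanged. This fact underlies the Dirichlet–Neumann isospectral domains of [LPP]; see also [BPB]. Combining it with a symmetry of the base was suggested by Müller's Kronecker conjugate polynomials [Mü]. The point here is to apply *different* symmetries of the pentagon to different summands of the permutation representation.

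## 2. The surfaces

Let $P\subset\mathbb H^2$ be the regular right-angled pentagon. It has area $\pi/2$. Label its sides cyclically by $j\in\mathbb Z/5$, and let $r_j$ be the reflection in side $j$. These reflections generate the discrete group
$$W=\langle r_0,\dots,r_4\mid r_j^2=(r_jr_{j+1})^2=1\rangle .$$
Every $W$-orbit meets $P$ exactly once. The stabilizer of a point of $P$ is generated by the reflections in the sides containing that point.

The union $H=P\cup r_0P$ is a right-angled hexagon. Name its sides $A,\dots,F$ as shown, and write $M$ for side 0 of $P$.

```
               A
         ______________
      F /       |      \ B
       /  r0 P  M   P   \
       \        |       /
      E \_______|______/ C
               D
```

Thus $B$ and $C$ are sides 2 and 3 of $P$, and $F=r_0B$, $E=r_0C$. These four sides have length $\ell$, as does $M$. The sides $A$ and $D$ are the doubles of sides 1 and 4, and have length $2\ell$.

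Let $V=(\mathbb Z/2)^3$ have basis $e_1,e_2,e_3$, and put $e_4=e_1+e_2+e_3$. Any three of the four *colours* $e_1,\dots,e_4$ form a basis of $V$. Define two colourings of the sides of $H$:

| | $A$ | $B$ | $C$ | $D$ | $E$ | $F$ |
|---|---|---|---|---|---|---|
| $\kappa_1$ | $e_1$ | $e_2$ | $e_1$ | $e_3$ | $e_2$ | $e_3$ |
| $\kappa_2$ | $e_1$ | $e_2$ | $e_3$ | $e_1$ | $e_4$ | $e_3$ |

**Definition.** Take eight copies $H_v$ of $H$, indexed by $v\in V$. For every $v$ and every side $Q$ of $H$, glue side $Q$ of $H_v$ to side $Q$ of $H_{v+\kappa_i(Q)}$ by the identity map. Call the result $X_i$.

Adjacent sides have different colours, so exactly four right angles meet at each vertex. Hence $X_i$ is a closed surface with a smooth metric of curvature −1. It is connected because the colours span $V$.

Every colour has odd coordinate sum. Orienting $H_v$ according to the parity of the coordinate sum of $v$ therefore orients $X_i$. There are 12 vertices, 24 edges and 8 faces, so the Euler characteristic is $-4$ and the genus is 3.

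### The Schreier graphs

The surface $X_i$ is tiled by sixteen pentagons. Write $(v,0)$ and $(v,1)$ for the copies of $P$ and $r_0P$ in $H_v$. The group $W$ acts on the right on the set $\Omega_i$ of tiles, with $r_j$ sending a tile to its neighbour across side $j$. Writing $\kappa=\kappa_i$, we have

$$
\begin{aligned}
(v,\delta)r_0&=(v,1-\delta),\\
(v,\delta)r_1&=(v+\kappa(A),\delta), & (v,\delta)r_4&=(v+\kappa(D),\delta),\\
(v,0)r_2&=(v+\kappa(B),0), & (v,1)r_2&=(v+\kappa(F),1),\\
(v,0)r_3&=(v+\kappa(C),0), & (v,1)r_3&=(v+\kappa(E),1).
\end{aligned}\tag{1}
$$

Let $\Gamma_i\subset W$ be the stabilizer of the tile $(0,0)$. Then $\Omega_i=\Gamma_i\backslash W$ and $X_i=\Gamma_i\backslash\mathbb H^2$. The dual graph of the tiling is the Schreier graph of the action (1).

## 3. Isospectrality

We write an orthogonal representation $\rho$ of $W$ on $\mathbb R^n$ as the tuple $(R_0,\dots,R_4)$, where $R_j=\rho(r_j)$. Put
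$$-\rho=(-R_0,\dots,-R_4).$$
If $\sigma$ is a permutation of the sides induced by a symmetry of $P$, put
$$\rho^\sigma=(R_{\sigma(0)},\dots,R_{\sigma(4)}).$$
Both are again representations of $W$.

For $\lambda\in\mathbb R$, let $m_\lambda(\rho)$ be the dimension of the space of smooth maps $\Phi:\mathbb H^2\to\mathbb R^n$ such that
$$\Delta\Phi=\lambda\Phi,\qquad \Phi(wp)=\rho(w)\Phi(p)\quad(w\in W,\ p\in\mathbb H^2).$$
This number depends only on the isomorphism class of $\rho$, and it is additive over direct sums.

Let $\pi_i$ be the permutation representation of $W$ on the real functions on $\Omega_i$, given by $(\pi_i(w)h)(\omega)=h(\omega w)$.

**Lemma 1.**

(a) *The multiplicity of $\lambda$ in the spectrum of $X_i$ is $m_\lambda(\pi_i)$.*

(b) *For all $\rho$ and $\sigma$ as above, $m_\lambda(\rho^\sigma)=m_\lambda(\rho)$.*

*Proof.* (a) A $\Gamma_i$-invariant eigenfunction $u$ on $\mathbb H^2$ gives a $\pi_i$-equivariant eigenfunction $\Phi$ by the formula $\Phi(p)(\Gamma_iw)=u(wp)$. The inverse correspondence is $u(p)=\Phi(p)(\Gamma_i)$.

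(b) Let $g$ be the symmetry of $P$ inducing $\sigma$, so that $gr_j=r_{\sigma(j)}g$. If $\Phi$ is $\rho$-equivariant, then $\Phi(gr_jp)=R_{\sigma(j)}\Phi(gp)$. Since $g$ is an isometry, $\Phi\mapsto\Phi\circ g$ is an isomorphism between the two spaces. ∎

**Proof of part 1 of the Theorem.** Put
$$I=\begin{pmatrix}1&0\\0&1\end{pmatrix},\qquad S=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad T=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad U=\frac{S+T}{\sqrt2}.$$
Then $U^2=I$, $USU=T$, $UTU=S$ and $TST=-S$.

For each character $\chi:V\to\{\pm1\}$, consider the two-dimensional space of functions $(v,\delta)\mapsto\chi(v)c_\delta$, where $(c_0,c_1)\in\mathbb R^2$. The representation $\pi_i$ is the direct sum of these eight spaces. Write $\chi_Q=\chi(\kappa_i(Q))$. By (1), each space is invariant, and $W$ acts on it by
$$\bigl(S,\ \chi_AI,\ \operatorname{diag}(\chi_B,\chi_F),\ \operatorname{diag}(\chi_C,\chi_E),\ \chi_DI\bigr).\tag{2}$$

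First suppose that $\chi(e_1)=1$, and put $\beta=\chi(e_2)$ and $\gamma=\chi(e_3)$. Then (2) becomes
$$
\begin{aligned}
&\bigl(S,\ I,\ \operatorname{diag}(\beta,\gamma),\ \operatorname{diag}(1,\beta),\ \gamma I\bigr)&&\text{for }X_1,\\
&\bigl(S,\ I,\ \operatorname{diag}(\beta,\gamma),\ \operatorname{diag}(\gamma,\beta\gamma),\ I\bigr)&&\text{for }X_2.
\end{aligned}
$$
This gives four summands for each surface:

| $k$ | $(\beta,\gamma)$ | $\rho_{1,k}$ | $\rho_{2,k}$ |
|---|---|---|---|
| 1 | $(1,1)$ | $(S,I,I,I,I)$ | $(S,I,I,I,I)$ |
| 2 | $(-1,1)$ | $(S,I,-T,T,I)$ | $(S,I,-T,T,I)$ |
| 3 | $(1,-1)$ | $(S,I,T,I,-I)$ | $(S,I,T,-I,I)$ |
| 4 | $(-1,-1)$ | $(S,I,-I,T,-I)$ | $(S,I,-I,-T,I)$ |

The other four characters are obtained from these by multiplying by the character that equals $-1$ on all four colours. This negates the last four entries of (2). Conjugation by $T$ then negates the first entry and fixes the others. Therefore
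$$\pi_i\cong\bigoplus_{k=1}^4\bigl(\rho_{i,k}\oplus(-\rho_{i,k})\bigr).\tag{3}$$

We now compare the rows. In rows 1 and 2 the two representations are equal.

For row 3, use the reflection $\sigma(j)=2-j$ of the pentagon. It sends $(R_0,\dots,R_4)$ to $(R_2,R_1,R_0,R_4,R_3)$, so
$$\rho_{1,3}^\sigma=(T,I,S,-I,I).$$
Conjugation by $U$ turns this into $(S,I,T,-I,I)=\rho_{2,3}$. Hence
$$\pm\rho_{2,3}\cong(\pm\rho_{1,3})^\sigma.\tag{4}$$

For row 4, use the reflection $\tau(j)=3-j$. It sends $(R_0,\dots,R_4)$ to $(R_3,R_2,R_1,R_0,R_4)$, so
$$(-\rho_{1,4})^\tau=(-T,I,-I,-S,I).$$
The conjugation $R\mapsto(TU)R(TU)^{-1}$ sends $T$ to $-S$ and $S$ to $T$. It turns this tuple into $(S,I,-I,-T,I)=\rho_{2,4}$. Hence
$$\pm\rho_{2,4}\cong(\mp\rho_{1,4})^\tau.\tag{5}$$

By (3), (4), (5) and Lemma 1(b), we have $m_\lambda(\pi_1)=m_\lambda(\pi_2)$ for every $\lambda$. By Lemma 1(a), the surfaces are isospectral. ∎

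**Remark.** The surfaces form a Sunada pair over a triangle orbifold. The group $\widehat W=W\rtimes\operatorname{Sym}(P)$ is the reflection group of the triangle with angles $\pi/2,\pi/4,\pi/5$. The representations $\rho$ and $\rho^\sigma$ induce isomorphic representations of $\widehat W$. So (3), (4) and (5) show that the permutation representations of $\widehat W$ on $\Gamma_1\backslash\widehat W$ and $\Gamma_2\backslash\widehat W$ are isomorphic. Dividing by their common kernel gives a Gassmann–Sunada triple of index 160.

## 4. The covering spectra differ

Let $X$ be a hyperbolic surface. Let $N_{<L}(X)$ and $N_{\le L}(X)$ be the normal subgroups of $\pi_1(X)$ generated by the closed geodesics of length $<L$ and $\le L$, respectively. The covering spectrum of Sormani and Wei [SW] can be described as follows (see [DGS, §2]):
$$\operatorname{CovSpec}(X)=\{L/2:\ N_{<L}(X)\ne N_{\le L}(X)\}.$$
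The reader may take this as the definition. It is plainly preserved by all isometries.

### 4.1. Geodesics in the tiling

Let $Q$ be a side of $H$, with adjacent sides $Q'$ and $Q''$, and write $\kappa=\kappa_i$. The edges of $X_i$ over $Q$ correspond to the four cosets of $\langle\kappa(Q)\rangle$ in $V$. The vertices over $Q\cap Q'$ correspond to the two cosets of $\langle\kappa(Q),\kappa(Q')\rangle$.

At its endpoint on $Q'$, side $Q$ of $H_v$ continues straight into side $Q$ of $H_{v+\kappa(Q')}$. The same holds with $Q''$ in place of $Q'$. So the preimage of $Q$ in $X_i$ is a disjoint union of simple closed geodesics, which we call *$Q$-curves*. They correspond to the cosets of $\langle\kappa(Q),\kappa(Q'),\kappa(Q'')\rangle$. Consequently:

- if $\kappa(Q')=\kappa(Q'')$, there are two $Q$-curves, each made of two edges;
- otherwise there is one $Q$-curve, made of four edges.

Similarly, the copy of $M$ in $H_v$ continues straight into the copies in $H_{v+\kappa(A)}$ and $H_{v+\kappa(D)}$. The eight copies of $M$ therefore form disjoint simple closed geodesics, the *$M$-curves*. There are four of them if $\kappa(A)=\kappa(D)$, and two otherwise.

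Reading off the colourings gives the lengths of all these curves:

| | $A$ | $B$ | $C$ | $D$ | $E$ | $F$ | $M$ |
|---|---|---|---|---|---|---|---|
| $X_1$ | $8\ell$ | $2\ell,2\ell$ | $4\ell$ | $8\ell$ | $2\ell,2\ell$ | $4\ell$ | $4\ell,4\ell$ |
| $X_2$ | $8\ell$ | $4\ell$ | $4\ell$ | $8\ell$ | $4\ell$ | $4\ell$ | $2\ell,2\ell,2\ell,2\ell$ |

### 4.2. Length estimates

The *folding maps* $\mathbb H^2\to W\backslash\mathbb H^2=P$ and $X_i\to P$ preserve the lengths of paths. The curves above fold onto the sides of $P$ as follows:
$$M\mapsto0,\qquad A\mapsto1,\qquad B,F\mapsto2,\qquad C,E\mapsto3,\qquad D\mapsto4.$$
Sides are always taken to include their endpoints.

**Lemma 2.** *A path in $P$ from side $j$ to side $j\pm2$ has length at least $\ell$. If equality holds, the path traces side $j\pm1$.*

*Proof.* Side $j\pm1$ is the common perpendicular of the lines containing sides $j$ and $j\pm2$. It is therefore the unique shortest path between those lines. ∎

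**Lemma 3.** *Let $\alpha$ be a nonconstant geodesic arc in $X_i$ whose endpoints both fold into side $j$. Suppose that, at its initial point, $\alpha$ is transverse to the curve over side $j$. Then $\alpha$ has length at least $2\ell$. If equality holds, $\alpha$ runs along a curve over side $j-1$ or side $j+1$.*

*Proof.* Lift $\alpha$ to $\mathbb H^2$ and move the lift by an element of $W$, obtaining an arc $\tilde\alpha$ that starts on side $j$ of $P$. Let $L_j$ be the line containing that side. The group $W_j=\langle r_{j-1},r_j,r_{j+1}\rangle$ preserves $L_j$.

We claim that the folded image of $\alpha$ meets side $j+2$ or side $j-2$. Suppose not, and let $P'$ be $P$ with those two sides removed. The stabilizer in $W$ of each point of $P'$ lies in $W_j$. Hence the sets $wW_jP'$, for $wW_j\in W/W_j$, are open and pairwise disjoint. Their union is the preimage of $P'$ under folding.

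Since $\tilde\alpha$ is connected, it lies in $W_jP'$. Its final point thus lies in a $W_j$-translate of side $j$, and so on $L_j$. A geodesic of $\mathbb H^2$ that meets $L_j$ twice is contained in $L_j$. This contradicts transversality and proves the claim.

The folded path therefore goes from side $j$ to side $j\pm2$ and back. By Lemma 2, its length is at least $2\ell$. If equality holds, its first half traces side $j\pm1$. Then $\alpha$ begins along a curve over that side. Since both are geodesics, $\alpha$ stays on that curve. ∎

### 4.3. In $X_1$, a new generator appears at length $4\ell$

**Proposition 4.** $N_{<4\ell}(X_1)\ne N_{\le4\ell}(X_1)$.

*Proof.* Fix a $B$-curve $b$. Let $\iota:\pi_1(X_1)\to\mathbb Z/2$ be the homomorphism given by the intersection number with $b$ modulo 2.

The $B$-curves of $X_1$ correspond to the cosets of $\langle e_1,e_2\rangle$, and so do the vertices over $B\cap C$. Thus $b$ contains exactly one vertex over $B\cap C$. The unique $C$-curve $c$ crosses $b$ at that vertex and meets it nowhere else. So $\iota(c)=1$, and $c$ has length $4\ell$.

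It remains to show that $\iota(\eta)=0$ for every closed geodesic $\eta$ of length less than $4\ell$. Let $Z$ be the union of the $B$-curves and the $E$-curves. These are four disjoint simple closed geodesics. If $\eta$ is contained in $Z$ or disjoint from $Z$, then $\iota(\eta)=0$. (Here $\iota(b)=0$ because $X_1$ is orientable.)

Otherwise $\eta$ meets $Z$ transversally. Under $\kappa_1$, the sides $B$ and $E$ have colour $e_2$, and all other sides have colour $e_1$ or $e_3$. So $Z$ separates the hexagons $H_v$ whose $e_2$-coordinate is 0 from those whose $e_2$-coordinate is 1. Hence $\eta$ crosses $Z$ at least twice, and the crossings divide $\eta$ into at least two arcs.

Each of these arcs has length at least $2\ell$:

- If both ends lie on $B$-curves, or both on $E$-curves, this follows from Lemma 3.
- If the arc joins a $B$-curve to an $E$-curve, its projection to $H$ must meet $M$. Its folded image then goes from side 2 to side 0 and on to side 3. Lemma 2 applies to both parts.

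Thus $\eta$ has length at least $4\ell$, a contradiction. We conclude that $N_{<4\ell}(X_1)\subset\ker\iota$, whereas $N_{\le4\ell}(X_1)\not\subset\ker\iota$. ∎

### 4.4. In $X_2$, no new generator appears at length $4\ell$

**Proposition 5.** $N_{\le4\ell}(X_2)=N_{\le2\ell}(X_2)$.

*Proof.* Cut $X_2$ along its four $M$-curves, each of length $2\ell$. This gives two pieces: the union $Y_0$ of the tiles $(v,0)$, and the union $Y_1$ of the tiles $(v,1)$.

The piece $Y_0$ is connected, because the colours $e_1,e_2,e_3$ of $A,B,C$ span $V$. The piece $Y_1$ is connected, because the colours $e_1,e_4,e_3$ of $D,E,F$ span $V$. Each piece is orientable, has four geodesic boundary components, and has area $8\cdot\pi/2=4\pi$. By Gauss–Bonnet its Euler characteristic is $-2$, so it is a sphere with four holes.

The fundamental group of a sphere with holes is normally generated by its boundary loops. Hence every loop contained in $Y_0$ or in $Y_1$ represents a conjugacy class in $N_{\le2\ell}(X_2)$.

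Now let $\eta$ be a closed geodesic of length at most $4\ell$, and suppose that it is contained in neither piece. Then it crosses the union of the $M$-curves transversally at least twice. By Lemma 3 with $j=0$, every arc between consecutive crossings has length at least $2\ell$. So there are exactly two arcs, each of length exactly $2\ell$.

By the equality case of Lemma 3, $\eta$ runs along the $A$-curve or the $D$-curve. Both are simple closed geodesics of length $8\ell$, so $\eta$ has length at least $8\ell$. This is a contradiction. Hence $\eta$ lies in $Y_0$ or $Y_1$, and its class lies in $N_{\le2\ell}(X_2)$. ∎

**Proof of part 2 of the Theorem.** Proposition 4 gives $2\ell\in\operatorname{CovSpec}(X_1)$. Proposition 5 gives $N_{<4\ell}(X_2)=N_{\le4\ell}(X_2)$, so $2\ell\notin\operatorname{CovSpec}(X_2)$. ∎

## 5. Equations

**Proof of part 3 of the Theorem.** The group $V$ acts isometrically on $X_i$ by translating the index $v$. The element $e_1$ reverses orientation, so the two orientations of $X_i$ give isomorphic Riemann surfaces.

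Let $V_0\cong(\mathbb Z/2)^2$ be the subgroup of vectors with even coordinate sum. It acts holomorphically. The quotient $X_i/V_0$ is the double of $H$, which is conformally a sphere. The covering $X_i\to X_i/V_0$ is branched at the six vertices, with monodromy $\kappa_i(Q)+\kappa_i(Q')$ at the vertex $Q\cap Q'$.

*The branch points.* Map $P$ conformally onto the upper half-plane. Because $P$ has a rotation of order 5, its vertices go to the vertices of a regular ideal pentagon. We may take these to be $0,1/\varphi,1,\varphi,\infty$, since the map $\xi\mapsto1/(\varphi-\xi)$ permutes these five points cyclically. Choose the orientation and normalization so that side 0 goes to the negative real axis and side 1 goes to $[0,1/\varphi]$.

Taking the square root maps $P$ onto the first quadrant, with $M$ on the imaginary axis. Schwarz reflection extends this to a conformal map $\zeta$ from $H$ onto the upper half-plane, and then to a coordinate on the sphere $X_i/V_0$. With $s=\sqrt\varphi$, the branch points and their monodromies are:

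| vertex | $A\cap B$ | $B\cap C$ | $C\cap D$ | $D\cap E$ | $E\cap F$ | $F\cap A$ |
|---|---|---|---|---|---|---|
| $\zeta$ | $1/s$ | $1$ | $s$ | $-s$ | $-1$ | $-1/s$ |
| $X_1$ | $e_1+e_2$ | $e_1+e_2$ | $e_1+e_3$ | $e_2+e_3$ | $e_2+e_3$ | $e_1+e_3$ |
| $X_2$ | $e_1+e_2$ | $e_2+e_3$ | $e_1+e_3$ | $e_2+e_3$ | $e_1+e_2$ | $e_1+e_3$ |

*The function fields.* In each case the branch points fall into three pairs with equal monodromy, and this partition determines the covering. Put
$$f_1=(\zeta-1)(t\zeta-1),\qquad f_2=(\zeta+1)(\zeta+t),\qquad f_3=(\zeta-t)(t\zeta+1).$$
For $X_1$, the three pairs are the zero sets of $f_1,f_2,f_3$ with $t=s$. For $X_2$, after replacing $\zeta$ by $-\zeta$, they are the zero sets with $t=-s$. The function field of $X_i$ is therefore
$$\mathbb C\bigl(\zeta,\sqrt{f_1/f_3},\sqrt{f_2/f_3}\bigr)$$
for the corresponding value of $t$.

*The quartic.* Put $d=f_1-f_2$ and $k=1-4t+t^2$. Direct expansion gives
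$$
\begin{aligned}
f_1+f_2&=(1+t)(\zeta^2+1),\\
(1-t)d+2f_3&=-k(\zeta^2-1),\\
td+(1-t)f_3&=(1+t)k\,\zeta .
\end{aligned}\tag{6}
$$
Substituting (6) into $(\zeta^2-1)^2+4\zeta^2=(\zeta^2+1)^2$ yields
$$(1+t^2)^2d^2+4(1-t)(1+4t+t^2)\,d f_3+8(1+t^2)f_3^2=k^2(f_1+f_2)^2 .$$
So $(x:y:z)=(\sqrt{f_1}:\sqrt{f_2}:\sqrt{f_3})$ maps $X_i$ into the quartic of the Theorem.

For $t=\pm s$ we have $(1+t)k\ne0$. By (6), the polynomials $f_1,f_2,f_3$ then span all polynomials of degree at most 2. Hence $\zeta$ is a rational function of $f_1/f_3$ and $f_2/f_3$, and the map is birational onto its image.

The image is an irreducible plane curve of geometric genus 3, so its degree is at least 4. It is therefore the whole quartic. An irreducible plane quartic of geometric genus 3 is smooth, so the map is an isomorphism. ∎

The numbers $\pm\sqrt\varphi$ are the two real roots of the irreducible polynomial $t^4-t^2-1$. The two curves are thus Galois conjugate.
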